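\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\kL}{\mathfrak{k}}
\newcommand{\pL}{\mathfrak{p}}
\newcommand{\mL}{\mathfrak{m}}
\newcommand{\hL}{\mathfrak{h}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\WF}{\operatorname{WF}}
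\newcommand{\dist}{\operatorname{dist}}
\newcommand{\df}{\operatorname{def}}

\begin{document}

\title{Global rigidity of toral actions of rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{lattices, Anosov actions, global rigidity, shadowing}
\subjclass{Primary: 37C85, Secondary: 22E40, 37D20}

\begin{abstract}
We study actions on tori of cocompact lattices in simple Lie groups of real
rank one. The action on the first homology is assumed to come, up to a bounded
factor, from a representation of the Lie group. We give an explicit inequality
for the highest weights which is necessary and sufficient for every homotopy
equivariant map to the torus to be homotopic to an equivariant one. Under this
inequality, every smooth Anosov or weakly hyperbolic action on the torus is
smoothly conjugate to an affine action. No invariant measure is assumed.
\end{abstract}

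\maketitle

\section{Introduction}

Let $G$ be a connected simple Lie group of real rank one with finite center,
which is not locally isomorphic to $\SL(2,\R)$. Let $\Gamma\subset G$ be a
cocompact lattice and let $\T^r=\R^r/\Z^r$. An action of $\Gamma$ on $\T^r$ by
homeomorphisms induces a representation $\rho\colon\Gamma\to\GL(r,\Z)$ on the
first homology, called its linear data. The action is affine if it has the form
\begin{equation}\label{affine}
\gamma\cdot x=\rho(\gamma)x+b(\gamma),\qquad b(\gamma)\in\T^r.
\end{equation}
The global rigidity problem has two parts. The first asks whether every action
with linear data $\rho$ is semiconjugate to an affine action. The second asks
whether every smooth action with linear data $\rho$ which contains an Anosov
diffeomorphism is smoothly conjugate to an affine action. Conjugacies and
semiconjugacies are always required to be homotopic to the identity.

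For lattices of higher rank this problem was studied by Hurder \cite{Hr}, Katok
and Lewis \cite{KL}, and Katok, Lewis and Zimmer \cite{KLZ}. Margulis and Qian
\cite{MQ} constructed conjugacies for actions with a fully supported invariant
measure, and Fisher and Whyte \cite{FW} extended their construction to actions
on other spaces. Brown, Rodriguez Hertz and Wang \cite{BRW} removed the
invariant measure. They solved both parts of the problem for actions with
hyperbolic linear data which lift to the universal covering, provided that all
simple factors of the Lie group have rank at least two. Their proof uses
commuting hyperbolic elements of the Lie group, and rank one groups offer no
substitute for these. For rank one lattices there are the infinitesimal
rigidity theorems of Zimmer \cite{Zi} and, for $\Sp(n,1)$ and $F_4^{-20}$, the
work of Fisher and Hitchman \cite{FH} on cocycle superrigidity. Both rest on
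Bochner formulas and need an invariant measure. The rigidity of affine actions
in rank one is among the problems discussed in the survey \cite{Fi}.

The aim of this paper is to prove global rigidity in rank one without an
invariant measure and without a lifting hypothesis. Some restriction on $\rho$
is needed. Many lattices in $\SO(n,1)$ map onto a non-abelian free group, whose
generators may be sent to arbitrary diffeomorphisms. We say that $\rho$
\emph{almost extends} if
\begin{equation}\label{almost}
\rho(\gamma)=\pi(\gamma)\kappa(\gamma),\qquad\gamma\in\Gamma,
\end{equation}
where $\pi\colon G\to\GL(r,\R)$ is a continuous representation and
$\kappa\colon\Gamma\to\GL(r,\R)$ is a representation whose image is relatively
compact and commutes with $\pi(G)$. This holds for the standard actions of
arithmetic lattices (see section \ref{subex}). For $\Sp(n,1)$, $n\ge2$, and
$F_4^{-20}$ it always holds on a subgroup of finite index, by superrigidity
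\cite{Co}.

To state the results we attach a number to each highest weight. Let $P=MAN$ be
a minimal parabolic subgroup of $G$. Let $H$ be the generator of the Lie
algebra of $A$ on which the simple restricted root takes the value $1$. Choose
a Cartan subalgebra containing $H$, and simple roots $\alpha_i$ with
$\alpha_i(H)\ge0$. Let $I$ be the set of $i$ with $\alpha_i(H)=1$. Let
$\omega_i$ be the fundamental weights. For a highest weight
$\lambda=\sum m_i\omega_i$ put
\begin{equation}\label{defd}
d_i(\lambda)=\lambda(H)-m_i-1\quad(i\in I),\qquad
d(\lambda)=\min_{i\in I}d_i(\lambda).
\end{equation}
If $G$ is locally isomorphic to $\SL(2,\C)$, we replace the minimum by the
maximum. Explicit formulas are given in \eqref{table}. If $\rho$ almost
extends, let $d(\rho)$ be the least value of $d(\lambda)$ on the highest
weights of the irreducible constituents of $\pi\otimes\C$.

Let $\Gamma$ act by homeomorphisms on a compact connected Hausdorff space $Z$.
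We call a continuous map $p\colon Z\to\T^r$ \emph{homotopy equivariant} if
$p\circ\gamma$ is homotopic to $\rho(\gamma)\circ p$ for every $\gamma$. We call
it \emph{equivariant} if it intertwines the action on $Z$ with some action of
the form \eqref{affine}. Our first result is topological.

\begin{theo}\label{thtop}
Let $\rho\colon\Gamma\to\GL(r,\Z)$ almost extend.

\noindent$\mathrm{(i)}$ Assume that $d(\rho)>0$. Then every homotopy
equivariant map $p\colon Z\to\T^r$ is homotopic to an equivariant map $h$,
which is unique up to a translation. One can choose $h$ so that a subgroup of
finite index acts linearly on $\T^r$. In particular, every action on $\T^r$
with linear data $\rho$ is semiconjugate to an affine action.

\noindent$\mathrm{(ii)}$ Assume that $d(\rho)\le0$. Then for some $Z$ there is a
homotopy equivariant map which is not homotopic to an equivariant map.

\noindent$\mathrm{(iii)}$ Assume that $d(\rho)<0$, that $\pi$ is nontrivial, and
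that $\Gamma$ is torsion free. Then there is an action on a torus with linear
data $\rho^{\oplus(r+1)}$ which is not semiconjugate to an affine action.
\end{theo}

Let $f$ be a diffeomorphism of a closed Riemannian manifold $Z$. A subbundle
$E\subset TZ$ is a \emph{strong stable bundle} of $f$ if there are a continuous
invariant splitting $TZ=E\oplus E'$ and $l\ge1$ such that
\[
|Df^lv|\le\tfrac12\min\{1,|Df^lv'|\}
\]
for all $z\in Z$ and all unit vectors $v\in E_z$, $v'\in E'_z$. As in
\cite{MQ}, an action is \emph{weakly hyperbolic} if finitely many elements of
$\Gamma$ have strong stable bundles which together span $TZ$ at every point.
An action which contains an Anosov diffeomorphism is weakly hyperbolic.

\begin{theo}\label{thsmooth}
Let $\Gamma$ act on $\T^r$ by $C^\infty$ diffeomorphisms. Assume that the action
is weakly hyperbolic, that its linear data $\rho$ almost extends, and that
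$d(\rho)>0$. Then the action is $C^\infty$ conjugate to an affine action.
\end{theo}

Thus such an action preserves a smooth volume and has a finite orbit. The
examples in Theorem \ref{thtop}\,(iii) are only continuous. We do not decide
whether Theorem \ref{thsmooth} remains true for some $\rho$ with $d(\rho)\le0$,
nor whether the space in (ii) can be a torus when $d(\rho)=0$.

Both theorems are deduced from two propositions. Let $\sigma$ be a
representation of $\Gamma$ on a finite-dimensional normed space $V$. For a map
$\Psi\colon\Gamma\to V$ put
\begin{equation}\label{defect}
D_\gamma\Psi(\delta)=\Psi(\gamma\delta)-\sigma(\gamma)\Psi(\delta).
\end{equation}
We call $\Psi$ a \emph{pseudo-orbit} if $D_\gamma\Psi$ is bounded for each
$\gamma\in\Gamma$. It is \emph{shadowed} by $v\in V$ if
$\Psi(\gamma)-\sigma(\gamma)v$ is bounded on $\Gamma$ (compare \cite{OT}).

\begin{prop}\label{propshadow}
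Let $\rho$ almost extend. If $d(\rho)>0$, every pseudo-orbit of $\rho$ is
shadowed by exactly one vector. If $d(\rho)\le0$, there is a pseudo-orbit $\Psi$
which is not shadowed. If $d(\rho)<0$, one can choose $\Psi$ so that every
$D_\gamma\Psi$ tends to zero at infinity.
\end{prop}

This is a counterpart in the supremum norm of Raghunathan's vanishing theorem
for first cohomology \cite{Ra}. For the adjoint representation one has $d>0$
for $\Sp(n,1)$, $n\ge2$, and $F_4^{-20}$, and $d=0$ for the remaining groups.
This agrees with Pansu's theorem on quasi-isometries \cite{Pa1}.

\begin{prop}\label{propreg}
Let $\rho$ almost extend. Let $\Gamma$ act on a closed connected manifold $Z$ by
$C^\infty$ diffeomorphisms, and assume that the action is weakly hyperbolic.
Then every equivariant map $h\colon Z\to\T^r$ is $C^\infty$. If $Z=\T^r$ and $h$
is homotopic to the identity, then $h$ is a diffeomorphism.
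\end{prop}

We spell out two cases. For $G=\Spin(n,1)$, $n\ge3$, write highest weights in
the usual coordinates $(\lambda_1,\lambda_2,\dots)$. Then
$d(\lambda)=|\lambda_2|-1$. For $n=3$ the representation
$\Sym^k\C^2\otimes\overline{\Sym^l\C^2}$ has $|\lambda_2|=|k-l|/2$.

\begin{cor}\label{corspin}
Let $G=\Spin(n,1)$, $n\ge3$. Let $\rho$ almost extend, and assume that some
$\rho(\gamma)$ has no eigenvalue of modulus one.

\noindent$\mathrm{(i)}$ If no highest weight of $\pi\otimes\C$ has
$|\lambda_2|=1/2$, then every action with linear data $\rho$ is semiconjugate to
an affine action. If the action is $C^\infty$ and contains an Anosov
diffeomorphism, it is $C^\infty$ conjugate to an affine action.

\noindent$\mathrm{(ii)}$ If some highest weight has $|\lambda_2|=1/2$ and
$\Gamma$ is torsion free, then a multiple of $\rho$ is the linear data of an
action which is not semiconjugate to an affine action.
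\end{cor}

For the groups with property (T) only finitely many weights are excluded.

\begin{cor}\label{corsp}
Let $\rho$ almost extend. Assume that $G=\Sp(n,1)$, $n\ge2$, and none of $0$,
$\omega_1$, $\omega_2$ is a highest weight of $\pi\otimes\C$, or that
$G=F_4^{-20}$ and $\pi\otimes\C$ has no constituent of dimension $1$ or $26$.
Then every action with linear data $\rho$ is semiconjugate to an affine action.
If the action is $C^\infty$ and weakly hyperbolic, it is $C^\infty$ conjugate to
an affine action.
\end{cor}

The idea of the proof of Proposition \ref{propshadow} is as follows. A
pseudo-orbit gives a function on $G$ which satisfies the differential equations
of a highest weight matrix coefficient up to bounded errors. We translate it by
$\exp(tH)$, rescale, and let $t\to\infty$. Pansu uses the geodesic flow in a
similar way in $L^p$-cohomology \cite{Pa2}. The error in the $i$-th equation is
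multiplied by $e^{-d_i(\lambda)t}$. If all these exponents are positive, the
limit is an exact matrix coefficient, and this produces the shadowing vector.
The step from shadowing to equivariant maps follows Franks \cite{Fr}. For
Proposition \ref{propreg} we use wavefront sets, in the manner of Rauch and
Taylor \cite{RT} and Fisher, Kalinin and Spatzier \cite{FKS}. The components of
$h$ are constant along so many strong stable foliations that no singular
covector is left.

Section \ref{secprel} contains the facts about highest weights that we need,
and examples. In section \ref{secshadow} we prove shadowing for $d(\lambda)>0$,
and in section \ref{secnoshadow} we construct pseudo-orbits without a shadow
for $d(\lambda)\le0$. Section \ref{secreg} deals with regularity. The theorems
and their corollaries are proved in section \ref{secmain}.

\section{Preliminaries}\label{secprel}

\subsection{}
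Let $\gL=\kL\oplus\pL$ be a Cartan decomposition of the Lie algebra of $G$ with
$H\in\pL$, and let $K$ be the corresponding maximal compact subgroup. Put
$a_t=\exp(tH)$. We normalize the metric of $G/K$ by $|H|=1$. The space $K/M$ is
a sphere of dimension at least two. Hence $M$ and $P$ are connected. We write
$\mL$ for the Lie algebra of $M$ and $\hL$ for the chosen Cartan subalgebra. For
$i\notin I$ one has $\alpha_i(H)=0$.

With Bourbaki's numbering, $I=\{1\}$ for $\so(n,1)$, $n\ge4$, $I=\{1,2\}$ for
$\so(3,1)$, $I=\{1,n\}$ for $\su(n,1)$, $I=\{2\}$ for $\mathfrak{sp}(n,1)$, and
$I=\{4\}$ for $\mathfrak f_4^{-20}$. Expressing the $\omega_i$ in terms of the
simple roots, we get
\begin{equation}\label{table}
d(\lambda)=\begin{cases}
|\lambda_2|-1,&\gL=\so(n,1),\ n\ge3,\\
m_1+\dots+m_n-\max\{m_1,m_n\}-1,&\gL=\su(n,1),\ n\ge2,\\
m_1+m_2+2(m_3+\dots+m_{n+1})-1,&\gL=\mathfrak{sp}(n,1),\ n\ge2,\\
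2m_1+4m_2+3m_3+m_4-1,&\gL=\mathfrak f_4^{-20}.
\end{cases}
\end{equation}
In particular, $d$ takes the same value on a representation and on its dual.

\subsection{}\label{subhw}
Let $(\pi,V)$ be an irreducible finite-dimensional complex representation of
$G$. In sections \ref{secshadow} and \ref{secnoshadow} we denote by $\lambda$
the highest weight of the dual $V^*$, and by $\phi\in V^*$ a highest weight
vector. Put $\mu=\lambda(H)$. Then $\mu>0$ unless $\lambda=0$. Let $X_i$ and
$Y_i$ be root vectors for $\alpha_i$ and $-\alpha_i$. By \cite[21.4]{Hu}, the
annihilator of $\phi$ in the enveloping algebra $U(\gL_\C)$ is the left ideal
generated by the elements
\begin{equation}\label{gens}
X_i,\qquad W-\lambda(W)\quad(W\in\hL_\C),\qquad Y_i^{m_i+1},
\end{equation}
where $i$ runs over all simple roots. Let $R$ be the action of $U(\gL_\C)$ on
distributions on $G$ by left invariant differential operators. For $v\in V$ one
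has
\begin{equation}\label{coeff}
R(u)\langle\phi,\pi(\cdot)^{-1}v\rangle=\langle u\phi,\pi(\cdot)^{-1}v\rangle,
\qquad u\in U(\gL_\C).
\end{equation}

\subsection{}
Let $\rho$ be as in \eqref{almost}. We fix a Euclidean norm on $\R^r$ which is
invariant under $\kappa(\Gamma)$. Then $|\rho(\gamma)v|=|\pi(\gamma)v|$.

\begin{lem}\label{lemzar}
The Zariski closure of $\rho(\Gamma)$ in $\GL(r,\R)$ contains $\pi(G)$.
\end{lem}

\begin{proof}
We may assume that $\pi$ is nontrivial. Let $G'$ be the Zariski closure of
$\pi(G)$. Its identity component is $\pi(G)$. The closure $C$ of
$\kappa(\Gamma)$ is compact, hence algebraic. Let $L\subset G'\times C$ be the
Zariski closure of the set of pairs $(\pi(\gamma),\kappa(\gamma))$. By the Borel
density theorem, the projection of $L$ to $G'$ contains $\pi(G)$. The kernel
$L_1$ of the projection $L\to C$ is cocompact in $L$. It is therefore a
noncompact algebraic group, and its Lie algebra is a nonzero ideal of
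$\pi(\gL)$. Since $\gL$ is simple, $L_1$ contains $\pi(G)\times\{1\}$. Now apply
the multiplication map $G'\times C\to\GL(r,\R)$.
\end{proof}

\subsection{}\label{subex}
Let $F\ne\Q$ be a totally real number field. Let $q$ be a quadratic form over
$F$ which has signature $(n,1)$ at one real place and is definite at the others.
Put $\mathbf G=\operatorname{Res}_{F/\Q}\Spin(q)$. Then $\mathbf G(\R)$ is the
product of $\Spin(n,1)$ and a compact group. A torsion free arithmetic subgroup
$\Gamma$ embeds as a cocompact lattice in the first factor.

Given $\lambda$, take the outer tensor product of the representations of highest
weight $\lambda$ of the factors of $\mathbf G(\C)$. It is defined over a number
field. Regard it as a representation over $\Q$ and choose a $\Gamma$-stable
lattice. This gives a representation $\rho$ which almost extends. The highest
weights of $\pi\otimes\C$ differ from $\lambda$ at most in the sign of the last
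coordinate. Hence $d(\rho)=|\lambda_2|-1$. The eigenvalues of $\pi(H)$ are
$\lambda_1,\lambda_1-1,\dots,-\lambda_1$. If $\lambda_1\notin\Z$, every
nontrivial element of $\Gamma$ acts on the torus by an Anosov automorphism. So
both cases of Corollary \ref{corspin} occur for every $n\ge3$.

\section{Shadowing for $d(\lambda)>0$}\label{secshadow}

Let $(\pi,V)$ be as in section \ref{subhw}, and let $\Psi\colon\Gamma\to V$ be a
pseudo-orbit of $\pi|_\Gamma$. We first turn $\Psi$ into a smooth function on
$G$. Choose $\chi\in C_c^\infty(G)$ with $\sum_{\gamma}\chi(\gamma g)=1$ for all
$g\in G$, and put
\begin{equation}\label{smoothing}
\Phi(g)=\sum_{\gamma\in\Gamma}\chi(\gamma g)\,\pi(\gamma g)^{-1}\Psi(\gamma).
\end{equation}
If $\Psi(\gamma)=\pi(\gamma)v$, then $\Phi(g)=\pi(g)^{-1}v$.

\begin{lem}\label{lemsmooth}
The following functions are bounded:
\begin{enumerate}
\item[(a)] $\gamma\mapsto\Phi(\gamma^{-1})-\Psi(\gamma)$;
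\item[(b)] $g\mapsto\Phi(gx)-\pi(x)^{-1}\Phi(g)$, for each $x\in G$;
\item[(c)] $R(u)\langle\phi,\Phi\rangle$, for each $u\in U(\gL_\C)$ with
$u\phi=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\delta\in\Gamma$ and $y\in G$ we have
\[
\Phi(\delta^{-1}y)=\pi(y)^{-1}\Psi(\delta)
+\sum_{\gamma\in\Gamma}\chi(\gamma y)\,\pi(\gamma y)^{-1}D_\gamma\Psi(\delta).
\]
If $y$ ranges over a compact set, only finitely many $\gamma$ contribute to the
sum. Hence the sum and each of its derivatives in $y$ are bounded on this set,
uniformly in $\delta$. Taking $y=1$ gives (a). The term
$\pi(y)^{-1}\Psi(\delta)$ contributes zero to (b), and by \eqref{coeff} also to
(c). Since $\Gamma$ is cocompact, (b) and (c) follow.
\end{proof}

Assume that $\lambda\neq0$. Put $F=\langle\phi,\Phi\rangle$ and
\[
F_t(g)=e^{-\mu t}F(ga_t),\qquad t\ge0.
\]

\begin{lem}\label{lemlimit}
As $t\to\infty$, the functions $F_t$ converge uniformly to a continuous function
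$f$, and $f-F$ is bounded. Let $u\in U(\gL_\C)$ satisfy $u\phi=0$ and
$[H,u]=wu$, where $\mu+w>0$. Then $R(u)F_t\to0$ uniformly, and so $R(u)f=0$ as a
distribution.
\end{lem}

\begin{proof}
We have $\frac{d}{dt}F_t(g)=e^{-\mu t}(R(H-\mu)F)(ga_t)$. By Lemma
\ref{lemsmooth}\,(c) this is $O(e^{-\mu t})$, uniformly in $g$. This gives the
first assertion. Since $\Ad(a_{-t})u=e^{-wt}u$, we have
\[
(R(u)F_t)(g)=e^{-(\mu+w)t}\,(R(u)F)(ga_t).
\]
By Lemma \ref{lemsmooth}\,(c) the right hand side tends to zero uniformly.
\end{proof}

\begin{lem}\label{lemrel}
Assume that $d(\lambda)>0$. Then $f$ is annihilated by all elements
\eqref{gens}.
\end{lem}

\begin{proof}
For $X_i$, for $W-\lambda(W)$, and for $Y_i^{m_i+1}$ with $i\notin I$ one has
$w\ge0$. For $Y_i^{m_i+1}$ with $i\in I$ one has $\mu+w=d_i(\lambda)$. If
$\gL\ne\so(3,1)$, Lemma \ref{lemlimit} therefore applies to all these elements.

Let $\gL=\so(3,1)$. We may assume that $d_2(\lambda)>0$. Only the relation
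$Y_1^{m_1+1}$ remains to be proved. The complexified Lie algebra of $P$ is
spanned by $\hL_\C$, $X_1$ and $X_2$, and $P$ acts on $\phi$ by a character
$\xi$. Since $P$ is connected, the relations already proved give
\begin{equation}\label{sl2a}
f(gp)=\xi(p)f(g),\qquad g\in G,\ p\in P.
\end{equation}
The unipotent group $\overline N$ opposite to $N$ is isomorphic to $\C$, and
$Y_2$ acts on it as a multiple of $\partial/\partial z$ or of
$\partial/\partial\bar z$. The convergence in Lemma \ref{lemlimit} is uniform, so
we may restrict to any coset of $\overline N$. Thus for every $g\in G$,
\begin{equation}\label{sl2b}
Y_2^{m_2+1}\bigl(f|_{g\overline N}\bigr)=0.
\end{equation}

Let $\mathcal S$ be the space of continuous functions on $G$ which satisfy
\eqref{sl2a} and \eqref{sl2b}. It is invariant under left translations, and it
is a Banach space for the supremum norm on $K$. The equation \eqref{sl2b} is
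elliptic, and the cosets $g\overline N$ provide charts of the compact manifold
$G/P$. By the interior elliptic estimates, the unit ball of $\mathcal S$ is
compact. Hence $\mathcal S$ has finite dimension. It follows that $f$ is a matrix
coefficient of a finite-dimensional representation of $G$. So $R(U(\gL_\C))f$ has
finite dimension. In a finite-dimensional module, a vector of weight $\lambda$
which is annihilated by $X_1$ is also annihilated by $Y_1^{m_1+1}$.
\end{proof}

\begin{prop}\label{proppos}
Assume that $d(\lambda)>0$. Then every pseudo-orbit of $\pi|_\Gamma$ is shadowed
by exactly one vector.
\end{prop}

\begin{proof}
By Lemma \ref{lemrel}, the formula $\langle u\phi,\Xi\rangle=R(u)f$ defines a
$V$-valued distribution $\Xi$ on $G$. It satisfies $R(W)\Xi=-\pi(W)\Xi$ for
$W\in\gL$. Hence all derivatives of $\pi(g)\Xi(g)$ vanish, and this distribution
is a constant $v\in V$. Thus $f=\langle\phi,\pi(\cdot)^{-1}v\rangle$.

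Replace $\Psi$ by $\Psi-\pi(\cdot)v$. Then $\langle\phi,\Phi\rangle$ is replaced
by $F-f$, which is bounded. By Lemma \ref{lemsmooth}\,(b),
$\langle x\phi,\Phi\rangle$ is now bounded for every $x\in G$. The vectors
$x\phi$ span $V^*$, so $\Phi$ is bounded. By Lemma \ref{lemsmooth}\,(a), $\Psi$
is bounded. Hence $v$ shadows the original pseudo-orbit.

For uniqueness, note that the vectors with bounded $\Gamma$-orbit have bounded
$G$-orbit. They form a $G$-invariant subspace. This subspace is proper because
$\mu>0$, and so it is zero.
\end{proof}

\section{Pseudo-orbits for $d(\lambda)\le0$}\label{secnoshadow}

We keep the notation of section \ref{subhw} and write $d=d(\lambda)$. The first
step is to find a function which violates only the relations of low weight in
\eqref{gens}.

\begin{lem}\label{lemf}
There is $f\in C^\infty(G)$ with the following properties.
\begin{enumerate}
\item[(a)] $f(ga_tn)=e^{\mu t}f(g)$ for all $g\in G$, $t\in\R$ and $n\in N$.
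\item[(b)] $f$ is not of the form $\langle\phi,\pi(\cdot)^{-1}v\rangle$ with
$v\in V$.
\item[(c)] If $u\phi=0$, then $|R(u)f(ka_t)|\le C_ue^{dt}$ for all $k\in K$ and
$t\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\gL=\su(n,1)$, let $J=\{j\}$, where $j\in I$ is chosen with
$d_j(\lambda)=d$. Otherwise let $J=I$. In all cases $d_j(\lambda)\le d$ for
$j\in J$. Consider the smooth right $P$-invariant functions $\zeta$ on $G$ with
$R(Y_i)\zeta=0$ for $i\in I\setminus J$. They form a space of infinite dimension.
This is clear if $J=I$. For $\su(n,1)$, the space $G/P$ is the unit sphere of
$\C^n$. One of the vectors $Y_1$, $Y_n$ is of type $(1,0)$ and the other is of
type $(0,1)$. So either all holomorphic or all antiholomorphic polynomials
satisfy the condition.

Fix $v_0\ne0$ in $V$ and put $f=\zeta\cdot\langle\phi,\pi(\cdot)^{-1}v_0\rangle$.
The second factor is real analytic and not identically zero. Hence we can choose
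$\zeta$ so that (b) holds. Property (a) is clear. By the Leibniz rule, $f$ is
annihilated by all elements \eqref{gens} except the $Y_j^{m_j+1}$ with $j\in J$.

For $j\in J$ put $f_j=R(Y_j^{m_j+1})f$. By the commutation relations, $f_j$ is
annihilated by all $X_i$ and has weight $\lambda-(m_j+1)\alpha_j$. Therefore
$R(U(\gL_\C))f_j$ is spanned by eigenfunctions of $R(H)$ with eigenvalues at most
$d_j(\lambda)\le d$. If $u\phi=0$, then $R(u)f$ lies in the sum of these modules.
This proves (c).
\end{proof}

\begin{prop}\label{propneg}
Assume that $d\le0$. Then $\pi|_\Gamma$ has a pseudo-orbit $\Psi$ which is not
shadowed. If $d<0$, one can choose $\Psi$ so that every $D_\gamma\Psi$ tends to
zero at infinity.
\end{prop}

\begin{proof}
If $\lambda=0$, take the square root of a word length. Let $\lambda\ne0$, and let
$f$ be as in Lemma \ref{lemf}. Choose a linear map $\psi\mapsto u_\psi$ from
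$V^*$ to $U(\gL_\C)$ with $u_\psi\phi=\psi$ and $u_\phi=1$. Define
$\Phi\colon G\to V$ by $\langle\psi,\Phi\rangle=R(u_\psi)f$, and put
$\Theta(g)=\pi(g)\Phi(g)$. For $W\in\gL$ we have
\[
\langle\psi,\pi(g)^{-1}R(W)\Theta(g)\rangle=R(Wu_\psi-u_{W\psi})f(g).
\]
The element $Wu_\psi-u_{W\psi}$ annihilates $\phi$. Put
$G^+=\{ka_t\colon k\in K,\ t\ge0\}$. By Lemma \ref{lemf}\,(c),
\begin{equation}\label{dtheta}
|\pi(g)^{-1}R(W)\Theta(g)|\le C|W|e^{dt},\qquad g=ka_t\in G^+.
\end{equation}

We claim that for every $L>0$ there is $C_L$ such that
\begin{equation}\label{theta2}
|\pi(g)^{-1}(\Theta(g')-\Theta(g))|\le C_Le^{dt}
\end{equation}
for all $g=ka_t$ and $g'$ in $G^+$ with $\dist(gK,g'K)\le L$. For $t\le L+1$ this
holds by compactness. Let $t>L+1$. Using polar coordinates, lift the unit speed
geodesic segment from $gK$ to $g'K$ to a path $k(s)a_{t(s)}$ starting at $g$, with
$k^{-1}\dot k$ orthogonal to $\mL$. Along this path $t(s)>1$ and
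$|t(s)-t|\le L$. Its left invariant velocity is
\[
\Ad(a_{-t(s)})(k^{-1}\dot k)+\dot tH.
\]
The $\pL$-component of the velocity has norm one. Decomposing $k^{-1}\dot k$
according to the restricted roots, we see that the norm of the $\kL$-component is
at most $\coth1$. The path ends in $g'M$. Since $M$ is compact and connected, we
can continue it inside $g'M\subset G^+$ to $g'$. We obtain a path in $G^+$ whose
length is bounded in terms of $L$. Integrating \eqref{dtheta} along it gives
\eqref{theta2}.

For $\gamma\in\Gamma$ choose $g_\gamma=k_\gamma a_{t_\gamma}\in G^+$ with
$\gamma g_\gamma\in K$, and put $\Psi(\gamma)=\pi(\gamma)\Theta(g_\gamma)$. Then
\[
D_\gamma\Psi(\delta)=\pi(\gamma\delta g_\delta)\,\pi(g_\delta)^{-1}
\bigl(\Theta(g_{\gamma\delta})-\Theta(g_\delta)\bigr).
\]
Here $\gamma\delta g_\delta\in\gamma K$, and the distance between
$g_{\gamma\delta}K$ and $g_\delta K$ does not depend on $\delta$. By
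\eqref{theta2} we get $|D_\gamma\Psi(\delta)|\le C_\gamma e^{dt_\delta}$. So $\Psi$
is a pseudo-orbit, and $D_\gamma\Psi$ tends to zero at infinity if $d<0$.

Suppose that $v$ shadows $\Psi$. Then $\pi(g_\gamma)^{-1}(\Theta(g_\gamma)-v)$ is
bounded. By \eqref{theta2} and cocompactness, $\Phi(g)-\pi(g)^{-1}v$ is bounded on
$G^+$. Its pairing with $\phi$ at $g=ka_t$ equals
\[
e^{\mu t}\bigl(f(k)-\langle\phi,\pi(k)^{-1}v\rangle\bigr).
\]
Hence $f=\langle\phi,\pi(\cdot)^{-1}v\rangle$ on $K$, and by Lemma \ref{lemf}\,(a)
on all of $G$. This contradicts Lemma \ref{lemf}\,(b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{propshadow}]
Let $\Psi$ be a map from $\Gamma$ to $\R^r$ and put
$\Psi'(\gamma)=\kappa(\gamma)^{-1}\Psi(\gamma)$. Form \eqref{defect} with $\rho$
for $\Psi$ and with $\pi$ for $\Psi'$. Then
\[
|D_\gamma\Psi'(\delta)|=|D_\gamma\Psi(\delta)|,\qquad
|\Psi'(\gamma)-\pi(\gamma)v|=|\Psi(\gamma)-\rho(\gamma)v|.
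\]
So we may replace $\rho$ by $\pi|_\Gamma$. Taking real and imaginary parts, we may
also pass to $\pi\otimes\C$, and then to its irreducible summands. The assertions
now follow from Propositions \ref{proppos} and \ref{propneg}.
\end{proof}

\section{Regularity of equivariant maps}\label{secreg}

Let $f$ be a $C^\infty$ diffeomorphism of a closed manifold $Z$ with a strong
stable bundle $E$. Then $E$ is tangent to an invariant foliation $\mathcal W$. Its
leaves are $C^\infty$, depend continuously on the point in the $C^\infty$ topology,
and are contracted exponentially by $f$ \cite{HPS}. Moreover, $\mathcal W$ is
absolutely continuous \cite{PS}, \cite{BP}. The following lemma goes back to
\cite{LMM} and \cite{RT}. We include the argument.

\begin{lem}\label{lemwf}
Let $\psi$ be a continuous function near $z\in Z$ which is constant on the local
leaves of $\mathcal W$. If $\xi\in T_z^*Z$ does not vanish on $E_z$, then $(z,\xi)$
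is not in the wavefront set $\WF(\psi)$.
\end{lem}

\begin{proof}
Choose coordinates $(x,y)$ centered at $z$ in which $E_z$ is horizontal and $E'_z$
is vertical. We may assume that the metric is Euclidean in this chart. The local
leaves are graphs $x\mapsto\Lambda(x,y)=(x,\theta(x,y))$ with $\theta(0,y)=y$, and
all $x$-derivatives of $\theta$ are continuous.

Let $\hat f$ be the map induced by $f$ on the bundle of tangent planes of
dimension $\operatorname{rank}E'$. Let $j$ be the smooth function on this bundle
which assigns to a plane the Jacobian of $f$ along it. Let $\hat\Lambda(x,y)$ be
the vertical plane at $\Lambda(x,y)$. By absolute continuity, the holonomy
$y\mapsto\theta(x,y)$ has the Jacobian
\begin{equation}\label{jac}
J(x,y)=\prod_{k\ge0}
\frac{j(\hat f^k\hat\Lambda(0,y))}{j(\hat f^k\hat\Lambda(x,y))}.
\end{equation}
Consider the planes in a cone around $E'$ whose base points lie on a local leaf. A
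power of $\hat f$ contracts both the base and the fibers of this set. After
rescaling the metric of the fibers, this power is a uniform contraction, and its
derivatives of each order are uniformly bounded. By the chain rule and induction
on the order, each $x$-derivative of positive order of $\hat f^k\hat\Lambda(x,y)$
decays exponentially in $k$, uniformly in $y$. Hence the logarithm of \eqref{jac}
may be differentiated term by term, and all $x$-derivatives of $J$ are bounded.

For a smooth cutoff function $\chi$ with small support around $z$, the Fourier
transform of $\chi\psi$ is
\[
\widehat{\chi\psi}(\eta)=\int\psi(0,y)\int\chi(\Lambda(x,y))\,J(x,y)\,
e^{-i\eta\cdot\Lambda(x,y)}\,dx\,dy.
\]
For $\eta$ in a small cone around $\xi$ one has
$|\partial_x(\eta\cdot\Lambda)|\ge c|\eta|$ on the support. Repeated integration
by parts in $x$ shows that $\widehat{\chi\psi}$ decreases rapidly in this cone.
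\end{proof}

For the rest of this section we make the assumptions of Proposition
\ref{propreg}. Let $\gamma_1,\dots,\gamma_k\in\Gamma$ have strong stable bundles
$E_1,\dots,E_k$ which span $TZ$. Let $\mathcal W_i$ be the foliation tangent to
$E_i$. Put
\[
V_i=\{v\in\R^r\colon\rho(\gamma_i)^lv\to0\ \text{as}\ l\to\infty\}.
\]

\begin{lem}\label{lemC}
The map $h$ is $C^\infty$.
\end{lem}

\begin{proof}
Let $z\in Z$ and $0\ne\xi\in T_z^*Z$. Let $\tilde h$ be a lift of $h$ to $\R^r$ near
$z$. The linear forms $\ell$ on $\R^r$ with $(z,\xi)\notin\WF(\ell\circ\tilde h)$
form a vector space $\mathcal L$. Let $v\in\R^r$ be annihilated by $\mathcal L$. We
have to show that $v=0$.

Let $\delta\in\Gamma$. The bundles $D\delta(E_i)$ span $TZ$, so for some $i$ the
covector $\xi$ does not vanish on $D\delta(E_i)$. This is a strong stable bundle of
$\gamma=\delta\gamma_i\delta^{-1}$. Join two points $y,y'$ of one of its local
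leaves by a path $c$ in the leaf. The diameter of $\gamma^lc$ tends to zero. The
endpoints of a lift of $h(\gamma^lc)$ to $\R^r$ differ by
$\rho(\gamma)^l(\tilde h(y')-\tilde h(y))$. By uniform continuity of $h$, this vector
tends to zero. Hence $\tilde h(y')-\tilde h(y)\in\rho(\delta)V_i$. By Lemma
\ref{lemwf}, every linear form which vanishes on $\rho(\delta)V_i$ belongs to
$\mathcal L$. Thus $v\in\rho(\delta)V_i$.

It follows that $\rho(\Gamma)v\subset V_1\cup\dots\cup V_k$. By Lemma \ref{lemzar}
the same holds for $\pi(G)v$. Since $G$ is connected and $\pi$ is analytic,
$\pi(G)v$ lies in a single $V_i$. On the linear span of $\pi(G)v$, the powers of
$\pi(\gamma_i)$ therefore tend to zero. On the other hand, $G$ acts on this span
with determinant one. Hence $v=0$.
\end{proof}

The last step adapts an argument of Liv\v{s}ic and Sinai \cite{LS} about invariant
densities.

\begin{lem}\label{lemdiffeo}
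Let $Z=\T^r$ and let $h$ be homotopic to the identity. Then $h$ is a
diffeomorphism.
\end{lem}

\begin{proof}
Put $\varphi=|\det Dh|$ and $U=\{\varphi>0\}$. Since $h$ has degree one, $U$ is
nonempty. Fix $i$, let $f$ be the diffeomorphism given by $\gamma_i$, and put
$J_l=|\det Df^l|$. Since $|\det\rho(\gamma_i)|=1$, equivariance gives
\begin{equation}\label{density}
\varphi(x)=\varphi(f^lx)\,J_l(x).
\end{equation}
Thus $f$ preserves the finite measure $\varphi\,dx$. By the Poincar\'e recurrence
theorem, the recurrent points of $f$ are dense in $U$.

Let $y$ lie on the local leaf of $\mathcal W_i$ through $x$. The distance between
$f^lx$ and $f^ly$ decays exponentially. Hence $J_l(y)\ge cJ_l(x)$, with $c>0$
independent of $x$, $y$ and $l$. Assume that $x\in U$ is recurrent. By
\eqref{density},
\[
\varphi(y)\ge c\,\varphi(x)\,\frac{\varphi(f^ly)}{\varphi(f^lx)}.
\]
Along a sequence of times both $f^lx$ and $f^ly$ converge to $x$. So
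$\varphi(y)\ge c\,\varphi(x)$. By continuity of $\varphi$ and of the foliation, this
inequality holds for all $x\in U$. Therefore $U$ and its complement are unions of
leaves of $\mathcal W_i$, for every $i$.

Suppose that the complement is nonempty. Lifting to $\R^r$, choose an open
Euclidean ball in $U$ whose boundary contains a point $y\notin U$. The leaves
through $y$ do not enter the ball, so they are tangent to its boundary at $y$. This
is impossible because the $E_i$ span $T_yZ$. Hence $h$ is a local diffeomorphism.
It is then a covering map of degree one.
\end{proof}

Lemmas \ref{lemC} and \ref{lemdiffeo} prove Proposition \ref{propreg}.

\section{Proofs of the theorems}\label{secmain}

\subsection{}
We begin with Theorem \ref{thtop}\,(i). Let $d(\rho)>0$. Fix a finite symmetric
generating set $S$ of $\Gamma$, and put
$\df(\Psi)=\max_{s\in S}\sup_\delta|D_s\Psi(\delta)|$. Since
\[
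D_{\gamma\gamma'}\Psi(\delta)=D_\gamma\Psi(\gamma'\delta)
+\rho(\gamma)D_{\gamma'}\Psi(\delta),
\]
the pseudo-orbits are the maps with $\df(\Psi)<\infty$. They form a Banach space
with norm $|\Psi(1)|+\df(\Psi)$. By Proposition \ref{propshadow}, the map
$(v,\beta)\mapsto\rho(\cdot)v+\beta$ is a continuous bijection from
$\R^r\oplus\ell^\infty(\Gamma,\R^r)$ onto this space. By the open mapping theorem,
the vector $v$ which shadows $\Psi$ satisfies
\begin{equation}\label{uniform}
|v|+\sup_\gamma|\Psi(\gamma)-\rho(\gamma)v|\le C\bigl(|\Psi(1)|+\df(\Psi)\bigr).
\end{equation}

Let $p\colon Z\to\T^r$ be homotopy equivariant. The map
$p\circ\gamma-\rho(\gamma)p$ is null-homotopic, so it lifts to a continuous map
$u_\gamma\colon Z\to\R^r$. The function
\begin{equation}\label{cocyc}
u_{\gamma\delta}-u_\gamma\circ\delta-\rho(\gamma)u_\delta
\end{equation}
takes values in $\Z^r$, and hence it is constant. Fix $z_0\in Z$ and put
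$\Psi_z(\gamma)=u_\gamma(z)-u_\gamma(z_0)$. Then $\Psi_z(1)=0$ and
\[
D_\gamma\Psi_z(\delta)=u_\gamma(\delta z)-u_\gamma(\delta z_0).
\]
So $\Psi_z$ is a pseudo-orbit, and $\df(\Psi_z)$ is bounded independently of $z$.
Let $w(z)$ be the vector which shadows it. By \eqref{uniform} and uniqueness, there
is $C'$ such that the graph of $w$ is the set of all $(z,v)$ with $|v|\le C'$ and
$|\Psi_z(\gamma)-\rho(\gamma)v|\le C'$ for every $\gamma$. This set is compact. Hence
$w$ is continuous.

Since \eqref{cocyc} is constant, we have
\[
\Psi_{\gamma z}(\delta)-\Psi_{\gamma z_0}(\delta)
=\Psi_z(\delta\gamma)-\rho(\delta)\Psi_z(\gamma).
\]
Regard both sides as pseudo-orbits in $\delta$ and compare the shadowing vectors.
This gives
\[
w(\gamma z)-w(\gamma z_0)=\rho(\gamma)w(z)-u_\gamma(z)+u_\gamma(z_0).
\]
Put $h=p+w$. Then $h(\gamma z)=\rho(\gamma)h(z)+b(\gamma)$, where $b(\gamma)$ is the
class of $u_\gamma(z_0)+w(\gamma z_0)$ in $\T^r$. Computing $h(\gamma\delta z)$ in two
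ways shows that $b$ is a cocycle. So \eqref{affine} is an action, and $h$ is
equivariant.

Any map homotopic to $h$ has the form $h+w'$ with $w'\colon Z\to\R^r$ continuous. If
it is equivariant, then each $w'\circ\gamma-\rho(\gamma)w'$ is constant. Therefore
\[
\rho(\gamma)(w'(z)-w'(z_0))=w'(\gamma z)-w'(\gamma z_0),
\]
which is bounded in $\gamma$. By the uniqueness in Proposition \ref{propshadow}, $w'$
is constant.

It remains to normalize $b$. A cocycle $c\colon\Gamma\to\R^r$ is a pseudo-orbit. By
Proposition \ref{propshadow}, the affine action on $\R^r$ defined by $c$ has exactly
one point with bounded orbit. This point is fixed, so $H^1(\Gamma,\R^r)=0$. The
cocycles with values in $\T^r$ form a compact Lie group whose Lie algebra consists of
the cocycles with values in $\R^r$. Hence the coboundaries form its identity
component, and $H^1(\Gamma,\T^r)$ is finite. Let $e$ be its order. Since $\T^r$ is
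divisible, we may translate $h$ so that $eb=0$. Then the orbit of $0$ is finite, and
its stabilizer acts linearly. This proves Theorem \ref{thtop}\,(i).

\subsection{}
Parts (ii) and (iii) use skew products. Let $\Gamma$ act on a compact connected
space $Y$. Let $c\colon\Gamma\times Y\to\R^r$ be continuous, with
$c(\gamma\delta,y)=c(\gamma,\delta y)+\rho(\gamma)c(\delta,y)$. Then $\Gamma$ acts on
$Z=Y\times\T^r$ by
\[
\gamma(y,x)=(\gamma y,\rho(\gamma)x+c(\gamma,y)),
\]
and the projection $p\colon Z\to\T^r$ is homotopy equivariant.

\begin{lem}\label{lemskew}
If $p$ is homotopic to an equivariant map, then the pseudo-orbit
$c(\cdot,y_1)-c(\cdot,y_0)$ is shadowed for all $y_0,y_1\in Y$.
\end{lem}

\begin{proof}
Let $p+w$ be equivariant, where $w\colon Z\to\R^r$ is continuous. For fixed $\gamma$,
the vector $c(\gamma,y)+w(\gamma z)-\rho(\gamma)w(z)$ does not depend on $z=(y,x)$.
Since $w$ is bounded, $w(y_1,0)-w(y_0,0)$ is a shadowing vector.
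\end{proof}

Let $d(\rho)\le0$. Let $Y$ be the set of pseudo-orbits $\Psi$ with $\Psi(1)=0$ and
$\df(\Psi)\le1$. It is convex, and it is compact for pointwise convergence. Put
\[
(\gamma\Psi)(\delta)=\Psi(\delta\gamma)-\rho(\delta)\Psi(\gamma),\qquad
c(\gamma,\Psi)=\Psi(\gamma).
\]
This defines an action on $Y$ and a continuous cocycle. Take the pseudo-orbit of
Proposition \ref{propshadow}, subtract an orbit, and rescale. We obtain an element
$y_1\in Y$ which is not shadowed. Lemma \ref{lemskew} with $y_0=0$ proves (ii).

Now make the assumptions of (iii). The representation $\pi$ is a proper map, so the
kernel of $\rho$ is finite and therefore trivial. Let $E$ be the space of real
$r\times r$ matrices, on which $\Gamma$ acts by left multiplication through $\rho$.
Let $T$ be the quotient of $E$ by the integral matrices. We use a variant of the
blow-up of Katok and Lewis \cite{KL}. Replace the origin of $T$ by the sphere of rays
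in $E$. Along this sphere attach the ball obtained by compactifying $E$ radially. The
resulting space $Y$ is homeomorphic to $T$, and the actions on the two pieces define
an action on $Y$. Collapsing the ball is an equivariant homotopy equivalence $Y\to T$.
So the linear data of $Y$ is $\rho^{\oplus r}$.

Let $y_0$ and $y_1$ be the zero matrix and the identity matrix in the attached copy of
$E$. Since $\rho$ is injective and has discrete image, $y_1$ has a neighborhood whose
$\Gamma$-translates are pairwise disjoint. Let $\chi\colon Y\to[0,1]$ be continuous,
supported in this neighborhood, and equal to $1$ at $y_1$. Let $\Psi$ be the
pseudo-orbit which Proposition \ref{propshadow} provides for $d(\rho)<0$. Put
\[
c(\gamma,y)=\sum_{\delta\in\Gamma}\chi(\delta^{-1}y)\,D_\gamma\Psi(\delta).
\]
The summands have disjoint supports and tend to zero uniformly. Hence $c$ is
continuous. It is a cocycle, because $c(\gamma,y)=Q(\gamma y)-\rho(\gamma)Q(y)$ for the
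function $Q(y)=\sum_\delta\chi(\delta^{-1}y)\Psi(\delta)$. Finally,
\[
c(\gamma,y_1)-c(\gamma,y_0)=\Psi(\gamma)-\rho(\gamma)\Psi(1),
\]
which is not shadowed. The action on the torus $Y\times\T^r$ has linear data
$\rho^{\oplus(r+1)}$. The last component of a semiconjugacy to an affine action would
be an equivariant map homotopic to $p$. By Lemma \ref{lemskew} there is no such map.
This completes the proof of Theorem \ref{thtop}.

\subsection{}
Under the assumptions of Theorem \ref{thsmooth}, apply Theorem \ref{thtop}\,(i) to the
identity map of $\T^r$. The resulting map $h$ is a $C^\infty$ diffeomorphism by
Proposition \ref{propreg}. This proves Theorem \ref{thsmooth}.

Let $\rho$ and $\gamma$ be as in Corollary \ref{corspin}. The eigenvalues of
$\rho(\gamma)$ have the same moduli as those of $\pi(\gamma)$. Since $\Gamma$ is
cocompact, $\gamma$ is conjugate in $G$ to an element of $K$ or of $MA$. It follows
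that $0$ is not an eigenvalue of $\pi(H)$. Hence all coordinates of all highest weights
of $\pi\otimes\C$ lie in $\frac12+\Z$. By \eqref{table}, we have $d(\rho)>0$ in case
(i) and $d(\rho)=-1/2$ in case (ii). So Corollary \ref{corspin} follows from Theorems
\ref{thtop} and \ref{thsmooth}.

By \eqref{table}, the weights with $d(\lambda)\le0$ are $0,\omega_1,\omega_2$ for
$\mathfrak{sp}(n,1)$ and $0,\omega_4$ for $\mathfrak f_4^{-20}$. The representation of
$F_4$ with highest weight $\omega_4$ is the one of dimension $26$. This gives Corollary
\ref{corsp}. \qed

\end{document}
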